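\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{jthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\widetilde X}

\begin{document}

\title[Arbitrary singularities and measured foliations]{Quadratic differentials with arbitrary singularities and measured foliations on a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hubbard--Masur theorem for quadratic differentials of infinite area on open Riemann surfaces. A measured foliation compatible with a principal part is realized by exactly one holomorphic quadratic differential with that principal part. The surface may have infinite type, and the differential may have essential singularities or infinitely many poles. This extends a theorem of Gupta and Wolf for finitely many poles on a compact surface. The proof combines harmonic maps to $\R$-trees with a maximal inequality that controls the bigons between two foliations.
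\end{abstract}

\maketitle

\section{Introduction}

On an open Riemann surface, a harmonic $1$-form is not determined by its periods: its behaviour at infinity must also be given. The method of orthogonal projection prescribes that behaviour up to a square-integrable error, and it works for singularities of any kind (see \cite[Ch.~V]{AS}). For quadratic differentials the periods are replaced by the horizontal measured foliation, and the compact case was settled in \cite{HM}.

\begin{jthm}[Hubbard--Masur]
On a compact Riemann surface of genus at least two, each class of measured foliations contains the horizontal foliation of exactly one holomorphic quadratic differential.
\end{jthm}

This has been extended in two directions. Gupta and Wolf \cite{GW1,GW2} allow finitely many poles on a compact surface, and prescribe the principal parts of $\sqrt q$ there. \v Sari\'c \cite{Sa1,Sa2,Sa3} allows an arbitrary surface, and shows that the differentials of \emph{finite area} correspond to the foliations of finite Dirichlet integral. The results on pairs of foliations in \cite{DGT} and \cite{SS} belong to these same two settings. Here we remove the restrictions on the surface and on the singularities together.

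For two quadratic differentials put
\[
\Delta(\phi,\psi)=\min_\pm\big|\sqrt\phi\pm\sqrt\psi\big|.
\]
Let $P$ be a quadratic differential defined on the complement $U$ of a compact subset of a Riemann surface $X$. It may be any holomorphic one, and Definition \ref{def:P} allows somewhat more. A holomorphic differential $q$ on $X$ \emph{has principal part $P$} if $\int_U\Delta(q,P)^2<\infty$. We write $Q(P)$ for the set of such $q$. At a pole this is the usual notion (Lemma \ref{lem:pole}).

A measured foliation $F$ has a \emph{Dirichlet integral relative to $P$}, denoted $\D_P(F)$. It is the squared $L^2$-distance from $F$ to the horizontal foliation of $P$, plus the area of the set where a leaf of $F$ fails to cross a vertical leaf of $P$ exactly once. We call $F$ \emph{compatible} with $P$ if $\D_P(F)<\infty$. Two compatible foliations are \emph{equivalent} if their leaf spaces can be matched equivariantly so that they agree at infinity. The precise definitions are in \S3. Let $\mathcal{MF}(P)$ be the set of equivalence classes, and let $F_q$ be the horizontal foliation of $q$. Our main result is:

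\begin{thm}\label{main}
Let $X$ be any non-compact Riemann surface other than $\C$ and $\C^*$. Given
\begin{itemize}
\item a principal part $P$, and
\item a measured foliation $F$ compatible with $P$,
\end{itemize}
there is a unique $q\in Q(P)$ such that $F_q$ is equivalent to $F$. Every member of $Q(P)$ then has a compatible foliation, so $q\mapsto[F_q]$ is a bijection from $Q(P)$ onto $\mathcal{MF}(P)$.

If $P$ is holomorphic and $U=X$, then $\mathcal{MF}(P)$ is non-empty, and for an absolute constant $C$ and all $q\in Q(P)$,
\begin{equation}\label{stab}
\frac13\int_X\Delta(q,P)^2\ \le\ \inf_{F\in[F_q]}\D_P(F)\ \le\ C\int_X\Delta(q,P)^2 .
\end{equation}
\end{thm}

Compatibility is automatic in the following two situations. We write $T_F$ and $T_q$ for the completed leaf spaces of $F$ and $F_q$ in the universal cover.

\begin{cor}\label{cor:germ}
Let $X$ be as above and let $P$ be any holomorphic quadratic differential defined outside a compact set. Let $F$ be a measured foliation with prong singularities that coincides with the horizontal foliation of $P$ outside a compact set. Then $F$ is realized by a unique $q\in Q(P)$. There is an equivariant isometry of $T_q$ onto $T_F$ under which the two collapsing maps are a bounded distance apart.
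\end{cor}

\begin{cor}\label{cor:qc}
Let $X$ be as above, let $g:X\to Y$ be an orientation-preserving diffeomorphism onto a Riemann surface, and let $\psi\not\equiv0$ be a holomorphic quadratic differential on $Y$ with $\eta=\int_X|\psi\circ g|\,|g_{\bar z}|^2<\infty$. Then there is a holomorphic $q$ on $X$ such that $T_q$ is equivariantly isometric to $T_\psi$ and
\[
\int_X\Delta\big(q,(\psi\circ g)\,g_z^2\,dz^2\big)^2\le20\eta .
\]
\end{cor}

\textit{Remarks.} (i) The main theorem of \cite{GW2} is the case where $X$ has finite type and $P$ has poles (see \S5). To our knowledge, Theorem \ref{main} is new already for one essential singularity on a compact surface, and for one higher order pole on a surface of infinite type. When $P=0$, the set $Q(P)$ consists of the integrable differentials and $\D_P$ is the Dirichlet integral. That case is \v Sari\'c's theorem, with the ideal boundary described by extremal length instead of geodesic laminations, and we claim no novelty for it.

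(ii) On a parabolic surface, agreement at infinity involves no estimate of distances. It says only that vertical rays go to the same ends of the leaf space. On other surfaces we also impose a metric boundary condition. Examples in \S5 show that neither condition can be dropped.

(iii) The theorem is false as stated on $\C$ and $\C^*$, because of the residue theorem. In the Appendix we prove it there when $P$ is holomorphic on the whole surface. The only exceptions left are $c\,dz^2$ and $c\,dz^2/z^2$ respectively, for which $Q(P)$ is a single point.

\medskip

As in \cite{Wolf,GW2}, we obtain $q$ as the Hopf differential of a harmonic map to a tree. Measuring energy relative to a model map is a familiar device for maps of infinite energy \cite{JZ,DM}. The energy bound in \cite{GW2} uses the rotational symmetry of the normal form at a pole, which is not available here. We replace it by a length--area inequality along the vertical leaves of $P$, a relative form of the argument of Marden and Strebel \cite{MS}. The limit is then taken using the convexity of energy \cite{KS}.

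The main new difficulty is uniqueness. The hypothesis $q\in Q(P)$ controls $\sqrt q$ only up to sign, and it gives no pointwise asymptotics. We use the maximal ergodic theorem to show that the bigons between the vertical leaves of $P$ and the horizontal leaves of $q$ have their corners in a set of finite area (Proposition \ref{bigon}). This determines the signs, and it shows that the distance between two solutions has finite energy.

\section{Background}

Throughout, $X$ is non-compact, $\X$ is its universal cover, and $\Gamma$ is the deck group. Norms of covectors are taken in any conformal metric, on which the integrals of their squares do not depend. We put $\E(\sigma)=\int_X|d\sigma|^2$.

\subsection{Principal parts}
The density $\Delta$ satisfies the triangle inequality, and
\begin{equation}\label{area}
\Delta(\phi,\psi)=\min_\pm\big|\Im\sqrt\phi\pm\Im\sqrt\psi\big|,\qquad |\psi|\le2|\phi|+2\Delta(\phi,\psi)^2 .
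\end{equation}

\begin{defn}\label{def:P}
Let $K\subset X$ be empty or a compact subsurface with smooth boundary, and let $U=X\setminus K$. A \emph{principal part} is a continuous quadratic differential $P$ on a neighborhood of $\overline U$ such that:
\begin{itemize}
\item on each component, either $P\equiv0$ or the zeros of $P$ are isolated;
\item away from the zeros, $P$ is smooth and $\Re\sqrt P$ is closed.
\end{itemize}
\end{defn}

Holomorphic differentials qualify. The extra generality is needed only for Corollary \ref{cor:qc}.

\begin{lem}\label{lem:pole}
Let $P$ have a pole of order $n\ge2$ at $z=0$, and let $q$ be holomorphic in a punctured neighborhood. Then $\Delta(q,P)$ is square-integrable near $0$ if and only if $q$ is meromorphic and, for suitable branches, $\sqrt q-\sqrt P=O(|z|^{-1/2})\,dz$.
\end{lem}

\begin{proof}
If $\Delta$ is square-integrable, then $z^nq$ is integrable by \eqref{area}, so $q$ is meromorphic. Moreover $q/P\to1$, since otherwise $\Delta\ge c|z|^{-1}$. Hence $q=P$, or $\Delta$ is comparable to $|z|^m$ with $m\in\frac12\mathbb Z$. This is square-integrable exactly when $m\ge-\frac12$. The converse is clear.
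\end{proof}

\subsection{Measured foliations}
A \emph{side} of a point $t$ in an $\R$-tree is a component of the complement of $t$. Sides are open. A \emph{branch point} has at least three sides, and a separable tree has only countably many branch points.

\begin{defn}
A \emph{measured foliation} $F$ consists of a complete $\R$-tree $T_F$ with an isometric action of $\Gamma$, and a locally Lipschitz equivariant \emph{collapsing map} $f:\X\to T_F$. We require that $f$ have dense image and that the preimage of every side be connected.
\end{defn}

A measured foliation in the usual sense, with singularities of three or more prongs, gives an example. Define a pseudo-distance on $\X$ as the infimum of the transverse measures of paths, and let $T_F$ be the completed metric quotient (see \cite{FLP,FW}). If two points map into one side, then so does a nearly minimizing path between them. Transverse arcs are mapped isometrically. The \emph{height} of a closed curve is its translation length in $T_F$.

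For holomorphic $q$ we write $c_q:\X\to T_q$ for the collapsing map of $F_q$. If $q\equiv0$, then $T_q$ is a point. Otherwise we use two facts about leaves in $\X$ from \cite{Streb}.
\begin{itemize}
\item A leaf that does not run into a zero is a properly embedded line. We call it \emph{regular}.
\item Among paths with the same endpoints, a vertical arc minimizes $\int|\Im\sqrt q|$ and a horizontal arc minimizes $\int|\Re\sqrt q|$.
\end{itemize}
A regular horizontal leaf is a whole fibre of $c_q$ unless its image is a branch point. Indeed, another point of the fibre would supply two sides from one half of $\X$, and the other half supplies a third. So almost every horizontal leaf is regular, is a whole fibre, and has an image with exactly two sides.

\begin{lem}\label{link}
Let $S^+$ and $S^-$ be different sides of a point of $T_F$. There are no four disjoint proper rays in $\X$ whose tails are mapped by $f$, in cyclic order, into $S^+,S^-,S^+,S^-$.
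\end{lem}

\begin{proof}
Join the first and third tails in $f^{-1}(S^+)$, and the other two in $f^{-1}(S^-)$. This gives two disjoint proper curves in the plane with linked ends, which is impossible.
\end{proof}

\subsection{Maps to $\R$-trees}
We use the Sobolev maps of \cite{KS}. Let $T$ be a complete separable tree. Adding the points of a dense sequence one at a time, we write a dense subtree as a union of segments $J_k$ with disjoint interiors. The projections $\pi_k:T\to J_k\subset\R$ satisfy $d(a,b)=\sum_k|\pi_ka-\pi_kb|$. For all but countably many $t\in J_k$, the fibre $\pi_k^{-1}(t)$ is a single point.

Let $v$ be a Sobolev map to $T$. The form $d(\pi_kv)$ vanishes almost everywhere on the preimage of a countable set. So at almost every point at most one of these forms is non-zero. We call it $dv$; it is defined up to sign. The energy density is $|dv|^2$. The \emph{Hopf differential} $\Phi_v=-4(\partial v)^2$ satisfies $\Im\sqrt{\Phi_v}=\pm dv$. We write $\Phi_F$ for $\Phi_f$, and note that $\Phi_{c_q}=q$.

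Let $v'$ be a second such map and let $\rho=d(v,v')$. Differentiating the series for $\rho$ gives, almost everywhere and for suitable signs,
\begin{equation}\label{drho}
d\rho=dv+dv',\qquad\text{hence}\qquad\Delta(\Phi_v,\Phi_{v'})\le|d\rho| .
\end{equation}
Where $\rho>0$, the sign of $dv$ is the one that is positive on the directions in which $v$ moves into a side not containing $v'$. The same holds with $v$ and $v'$ exchanged. By \cite[\S2.2]{KS}, the map $m$ to the midpoint of $v$ and $v'$ satisfies
\begin{equation}\label{mid}
2|dm|^2\le|dv|^2+|dv'|^2-\tfrac12|d\rho|^2 .
\end{equation}

We also need the following standard facts (see \cite[Theorem 2.4.6]{KS}, \cite{DDW}, \cite{FW}).

\begin{lem}\label{harm}
Let $u:\X\to T$ be equivariant and locally energy minimizing. Then $u$ is locally Lipschitz and $q=\Phi_u$ is holomorphic. Moreover $u=p\circ c_q$, where $p:T_q\to T$ is equivariant, $1$-Lipschitz, and isometric on the image of each vertical arc.
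\end{lem}

Away from the zeros of $q$, the map $c_q$ is locally a harmonic function followed by a geodesic. The distance between two geodesics in a tree is jointly convex in their parameters. So the distance between two such maps into a common tree is subharmonic, as is the distance from one of them to a closed subtree. The zeros are removable by continuity.

\subsection{Dirichlet potentials}
Fix a closed disk $Z\subset X$. Let $W_0$ be the closure of $C_c^\infty(X)$ in the norm $(\E(\sigma)+\int_Z\sigma^2)^{1/2}$. The surface is \emph{parabolic} if $1\in W_0$. Otherwise $\int_Z\sigma^2\le C\E(\sigma)$ on $W_0$.

A path is \emph{divergent} if it eventually leaves every compact set. A property holds for \emph{almost every divergent path} if there is a square-integrable length density $\lambda$ that gives infinite length to every path where the property fails. The surface is parabolic exactly when the family of all divergent paths is exceptional in this sense \cite[Ch.~IV]{AS}. The next lemma is classical.

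\begin{lem}\label{pot}
Let $\sigma$ be locally Lipschitz with $\E(\sigma)<\infty$.
\begin{enumerate}
\item[(a)] $\sigma\in W_0$ if and only if $\sigma\to0$ along almost every divergent path.
\item[(b)] If $\sigma\in W_0$, and $w$ is locally Lipschitz and subharmonic with $0\le w\le\sigma$, then $w$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\sigma_n\in C_c^\infty$ converge to $\sigma$. By Fuglede's lemma \cite{Fu}, a subsequence converges uniformly on almost every divergent path, so $\sigma\to0$ there.

Conversely, by Royden's decomposition, $\sigma$ is the sum of an element of $W_0$ and a harmonic function $h$ of finite energy. If $X$ is parabolic, then $h$ is constant and lies in $W_0$. Otherwise, note that $h\to0$ along every divergent path of finite $\lambda$-length, for some $\lambda\in L^2$. Suppose $h$ is not constant. The gradient lines through a short level arc are, with countably many exceptions, divergent in both directions. Almost all have finite $\lambda$-length, since $\int\lambda|dh|<\infty$. On such a line $h$ is strictly monotone and tends to $0$ at both ends, which is absurd. So $h$ is constant, and the constant is $0$.

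(b) With $\sigma_n$ as above, $\phi_n=(w-\sigma+\sigma_n)^+$ has compact support. Subharmonicity gives $\int\langle dw,d\phi_n\rangle\le0$, so $\E(\phi_n)\le\E(\sigma-\sigma_n)\to0$. Finally, $\phi_n\to w$ in $L^2_{\rm loc}$.
\end{proof}

\section{Space of measured foliations with a given principal part}

\subsection{Vertical rays}
Fix a principal part $P$. Where $P\neq0$, write $dx=\Re\sqrt P$ and $dy=\Im\sqrt P$, and measure lengths and areas in the metric $|P|$. The \emph{vertical leaves} are the integral curves of $\ker dx$ in $U$, parametrized by arclength $s$. The area form is $dA=|dx|\,ds$. Since $dx$ is closed, the partially defined unit speed flow on \emph{directed points} (points with a vertical direction) preserves area.

A \emph{ray} is a maximal forward orbit. ``Almost every ray'' refers to the area of the set of initial points. A ray is \emph{recurrent} if it crosses some compact transverse arc infinitely often. For $g\ge0$, let $Mg(z)$ be the supremum of the averages of $g$ over vertical arcs with an endpoint at $z$.

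\begin{lem}\label{rays}
\begin{enumerate}
\item[(a)] Almost every ray ends on $K$, is divergent, or is recurrent. Almost every recurrent ray starting in a measurable set of directed points returns to that set at arbitrarily late times.
\item[(b)] A function in $L^1(dA)$ is integrable on almost every divergent ray. A property of almost every divergent path holds for almost every divergent ray of finite length.
\item[(c)] If $\sigma$ is locally Lipschitz and $\E(\sigma)<\infty$, then $\sigma(\beta(s))=o(s)$ on almost every ray $\beta$ of infinite length.
\item[(d)] The set $\{Mg\ge\frac12\}$ has area at most $C\int g^2dA$, where $C$ is absolute.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A ray of none of the three types converges to an isolated zero. Such rays cross arbitrarily small circles about that zero, and the $|dx|$-measure of these circles tends to $0$. So they form a null set. The second assertion is Poincar\'e recurrence for the return map to a transverse arc.

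(b) The rays that leave a compact transverse arc and never return to it are disjoint as directed rays, so Fubini's theorem applies to them. Every divergent ray ends with such a ray, for one of countably many arcs. For the second assertion, apply the first to $\lambda^2/|P|$ and use Cauchy--Schwarz.

(c) We have $\partial_s\sigma\in L^2(dA)$. On divergent rays, (b) gives $\sigma=O(\sqrt s)$. On recurrent rays, $\sigma(\beta(s))/s$ converges almost everywhere by the ergodic theorem for $L^2$ functions on a $\sigma$-finite space \cite{Kr}. The limit is $0$ by recurrence.

(d) Make the flow complete by attaching abstract half-lines to the rays of finite length, and set $g=0$ on them. Then apply the maximal ergodic inequality \cite{Kr}.
\end{proof}

\subsection{Compatible foliations}

\begin{defn}
Let $z\in U$ with $P(z)\ne0$, and let $\beta$ be a lift to $\X$ of the vertical leaf through $z$, with $\beta(0)$ over $z$. The point $z$ is \emph{good} for $F$ if $f\circ\beta$ maps $\{s>0\}$ and $\{s<0\}$ into two different sides of $f(\beta(0))$. Let $B_F$ be the set of such $z$ that are not good, and put
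\[
\D_P(F)=\int_U\Delta(\Phi_F,P)^2+\int_{B_F}|P| .
\]
The foliation $F$ is \emph{compatible} with $P$ if $\D_P(F)<\infty$.
\end{defn}

Enlarging $K$ shortens the vertical leaves, so it does not increase $\D_P(F)$. For compatible $F$, the function
\[
g_F=\mathbf 1_{B_F}+\Delta(\Phi_F,P)/|P|^{1/2}
\]
lies in $L^2(dA)$. Write $f_s=df(\partial_s)$. Let $a$ be a lifted vertical arc with endpoints $z,z'$. Its good points are mapped injectively into the segment $[f(z),f(z')]$. So on almost every leaf, the area formula gives
\begin{equation}\label{cross}
d(f(z),f(z'))\ \ge\ \int_{a\setminus B_F}|f_s|\,ds\ \ge\ \int_a(1-g_F)\,ds .
\end{equation}
By Lemma \ref{rays}(b), almost every divergent ray $\beta$ of infinite length therefore satisfies
\begin{equation}\label{escape}
d\big(f(\beta(0)),f(\beta(s))\big)\ge s-O(\sqrt s).
\end{equation}
In particular $f\circ\beta$ converges to an end of $T_F$. Here and below we use the same letter for a ray and its lift.

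\subsection{Equivalence}

\begin{defn}
Two compatible foliations $F,F'$ are \emph{equivalent} if $T_F$ and $T_{F'}$ embed isometrically and equivariantly in one tree, in such a way that:
\begin{enumerate}
\item[(E1)] $f$ and $f'$ converge to the same end along almost every divergent vertical ray of infinite length;
\item[(E2)] $\rho=d(f,f')$ tends to $0$ along almost every divergent path.
\end{enumerate}
\end{defn}

We may take the common tree to be complete and separable. The relation is transitive, because two trees glued along a closed subtree form a tree. Equivalent foliations give the same height to every closed curve. Condition (E2) is empty when $X$ is parabolic. At a pole of order at least three, (E1) says that the foliated half-planes are matched according to their asymptotic directions.

\begin{prop}\label{equiv}
Let $F,F'$ be compatible with $P$, with their trees embedded in a common tree. Then {\rm(E1)} and {\rm(E2)} both hold if and only if $\rho\in W_0$.
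\end{prop}

\begin{proof}
If $\rho\in W_0$, then (E2) holds by Lemma \ref{pot}(a), and (E1) follows from \eqref{escape} and Lemma \ref{rays}(c).

Conversely, assume (E1) and (E2). By Lemma \ref{pot}(a) it suffices to prove $\E(\rho)<\infty$. By \eqref{area}, $|df|^2+|df'|^2$ is integrable over $K$, over $\{P=0\}$, and over any set of finite area. So we may discard these sets, including the one where $\max(g_F,g_{F'})\ge\frac12$.

The remaining points are good for both foliations. At such a point, each of $df$ and $df'$ in \eqref{drho} is within $\frac12$ of $dy$ or of $-dy$. If the two signs are opposite, then $|d\rho|\le g_F+g_{F'}$, which is square-integrable. If they agree, there is a vertical direction on which $df$ and $df'$ both exceed $\frac12$. Let $A$ be the set of directed points obtained in this way. Almost everywhere on $A$ we have $\partial_s\rho\ge1$, and hence $\rho>0$. It remains to show that $A$ has finite area.

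Let $\beta$ be the ray from a typical $z\in A$. Along it, $f$ starts into a side of $f(z)$ that does not contain $f'(z)$. It stays in that side because $z$ is good. The same is true of $f'$. So for all $s>0$,
\begin{equation}\label{trap}
[f(z),f'(z)]\subset[f(\beta(s)),f'(\beta(s))],\qquad\rho(\beta(s))>\rho(z)>0 .
\end{equation}
We treat the three types of rays in turn.

\emph{Divergent rays.} Property \eqref{trap} contradicts (E1) if the length is infinite. It contradicts (E2) and Lemma \ref{rays}(b) if the length is finite. So these $z$ form a null set.

\emph{Recurrent rays.} Almost every such ray returns to $A$ at a point $z_1$, where $\rho(z_1)>\rho(z)$. Choose a rational $r$ between these values. By \eqref{trap} for $z_1$, the ray never again enters $A\cap\{\rho<r\}$, which contains $z$. By Lemma \ref{rays}(a), these $z$ form a null set.

\emph{Rays ending on $K$.} On a directed leaf that ends on $K$, the restriction of $\rho$ to $A$ is strictly increasing by \eqref{trap}, and is at most $\max_K\rho$. Since $\partial_s\rho\ge1$ on $A$, the leaf meets $A$ in length at most $\max_K\rho$. So these $z$ have area at most $\max_K\rho\cdot\int_{\partial K}|dx|$.
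\end{proof}

\subsection{Bigons}

\begin{prop}\label{bigon}
Suppose some foliation $F$ is compatible with $P$. Then $F_q$ is compatible with $P$ for every $q\in Q(P)$, and for an absolute constant $C$,
\[
\D_P(F_q)\le C\Big(\int_U\Delta(q,P)^2+\D_P(F)+\int_X\Delta(\Phi_F,q)^2\Big)<\infty .
\]
\end{prop}

\begin{proof}
The right side is finite by the triangle inequality. If $q\equiv0$, then $\Delta(q,P)^2=|P|$ and there is nothing to prove. Otherwise put
\[
g=\Delta(q,P)/|P|^{1/2},\qquad k=\Delta(\Phi_F,q)/|q|^{1/2}.
\]
Let $M'$ be the maximal operator along the \emph{horizontal} leaves of $q$ in $X$, in the metric $|q|$. We claim that almost every $z$ with
\begin{equation}\label{three}
Mg(z)<\tfrac12,\qquad Mg_F(z)<\tfrac12,\qquad M'k(z)<\tfrac12
\end{equation}
is good for $F_q$.

Lift $z$ to $\X$. Let $\beta$ be its vertical leaf for $P$, and $\ell$ its horizontal leaf for $q$. We may assume that $\ell$ is regular and is a fibre of $c_q$. Since $g(z)\le\frac12$, the two leaves cross transversely at $z$. So $z$ is good unless $\beta$ meets $\ell$ again, at a point $z'$. In that case let $a\subset\beta$ and $b\subset\ell$ be the arcs from $z$ to $z'$. Let $|a|>0$ be the $P$-length of $a$, and $|b|$ the $q$-length of $b$.

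The arc $b$ minimizes $\int|\Re\sqrt q|$, and $\Re\sqrt P$ vanishes along $a$. Hence
\[
|b|\le\int_a|\Re\sqrt q|\le\int_ag\,ds\le\tfrac12|a| .
\]
On the other hand $\Im\sqrt q$ vanishes along $b$, so $f$ has speed at most $k$ on $b$. Together with \eqref{cross} this gives
\[
\tfrac12|a|\le d(f(z),f(z'))\le\int_bk\,|q|^{1/2}\le\tfrac12|b| .
\]
These two inequalities are inconsistent, which proves the claim.

Lemma \ref{rays}(d) bounds the $P$-area of the sets where the first two conditions of \eqref{three} fail. The same lemma, applied to $-q$ with $K$ empty, bounds the $q$-area of the set where the third fails. Its $P$-area is then bounded by \eqref{area}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix $P$ and a compatible foliation $F$. By Proposition \ref{bigon}, all the foliations $F_q$ with $q\in Q(P)$ are compatible.

\section*{Uniqueness}

\begin{prop}\label{unique}
If $q,q'\in Q(P)$ have equivalent foliations, then $q=q'$.
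\end{prop}

\begin{proof}
The function $\rho=d(c_q,c_{q'})$ is subharmonic, and it lies in $W_0$ by Proposition \ref{equiv}. By Lemma \ref{pot}(b) it is constant. Then $\Delta(q,q')=0$ by \eqref{drho}.
\end{proof}

\section*{Existence}

Let $\mathcal C$ be the set of equivariant, locally Sobolev maps $v:\X\to T_F$ that agree with $f$ outside the preimage of some compact subset of $X$. For $v\in\mathcal C$ put
\[
I(v)=\int_X\big(|dv|^2-|df|^2\big),\qquad\rho_v=d(v,f).
\]

\subsection{Energy bounds}

\begin{lem}\label{calib}
For every $v\in\mathcal C$,
\[
I(v)\ge\int_K\big(|dv|^2-|df|^2\big)+\int_U\Delta(\Phi_v,P)^2-3\D_P(F)-2\int_{\partial K}\rho_v|dx| .
\]
\end{lem}

\begin{proof}
Choose a compact smooth subsurface $\Omega$ whose interior contains $K$ and the support of $\rho_v$. Where $P\ne0$ we have
\[
|dv|^2=\Delta(\Phi_v,P)^2+(2|v_s|-1)|P| ,
\]
and where $P=0$ the last term is absent. The same holds for $f$. Also $2|f_s|\le3+\Delta(\Phi_F,P)^2/|P|$. Put $e=|v_s|-\mathbf 1_{U\setminus B_F}|f_s|$. Subtracting the two identities gives
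\begin{equation}\label{excess}
I(v)\ge\int_K\big(|dv|^2-|df|^2\big)+\int_U\Delta(\Phi_v,P)^2-3\D_P(F)+2\int_{\Omega\setminus K}e\,dA .
\end{equation}

The map $v$ is absolutely continuous on almost every leaf. So for an arc $a$ with endpoints $z,z'$ on such a leaf, \eqref{cross} gives
\begin{equation}\label{arc}
\int_ae\,ds\ge d(v(z),v(z'))-d(f(z),f(z'))\ge-\rho_v(z)-\rho_v(z').
\end{equation}
The set $\Omega\setminus K$ has finite area. So, up to a null set, it consists of vertical arcs with both endpoints on $\partial K\cup\partial\Omega$, together with an invariant set $V$ of complete leaves. By \eqref{arc}, the arcs contribute at least $-\int_{\partial K}\rho_v|dx|$ to $\int e\,dA$. On $V$, integrate \eqref{arc} over all arcs of length $L$. This gives $L\int_Ve\,dA\ge-2\int_V\rho_v\,dA$. Letting $L\to\infty$, we get $\int_Ve\,dA\ge0$.
\end{proof}

The boundary term is linear in $\rho_v$. To absorb it on a parabolic surface, we use the group action.

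\begin{lem}\label{proper}
If $\Gamma$ is non-abelian, there are $\gamma_1,\gamma_2\in\Gamma$, $o\in T_F$ and $C>0$ with $d(a,o)\le C+d(a,\gamma_1a)+d(a,\gamma_2a)$ for all $a\in T_F$.
\end{lem}

\begin{proof}
The group $\Gamma$ is free. Choose $\gamma_1,\gamma_2$ that do not commute. Let $A_i$ be the axis or the fixed subtree of $\gamma_i$, so that $d(a,\gamma_ia)\ge2d(a,A_i)$ (see \cite{CM}). The lemma follows if $A_1\cap A_2$ is empty or bounded.

Otherwise there are two cases. Either $\gamma_1$ and $\gamma_2$ fix a common segment pointwise, or $A_1\cap A_2$ contains a ray. In the second case, every element of the commutator subgroup of $\langle\gamma_1,\gamma_2\rangle$ fixes a subray pointwise. In both cases $\Gamma$ has a non-abelian subgroup, any two elements of which fix a common segment pointwise.

This subgroup is a non-elementary Fuchsian group, so it contains two hyperbolic elements whose axes in $\X$ cross. Both preserve two sides $S^\pm$ of an interior point of their fixed segment. The sets $f^{-1}(S^\pm)$ are non-empty, open, connected and invariant under both elements. So $f^{-1}(S^+)$ contains a curve joining the ideal fixed points of the first element, and $f^{-1}(S^-)$ contains one for the second. These curves must meet, a contradiction.
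\end{proof}

\begin{lem}\label{bounded}
On $\{v\in\mathcal C:I(v)\le1\}$, the functional $I$ is bounded below, and $\E(\rho_v)+\int_Z\rho_v^2$ is bounded above.
\end{lem}

\begin{proof}
For this proof only, enlarge $K$ so that it is connected and contains $Z$. If $\Gamma$ is non-abelian, arrange also that $K$ contains loops representing $\gamma_1,\gamma_2$. Constants may depend on $F$, $P$ and $K$, but not on $v$. Put $N^2=\E(\rho_v)+\int_K|dv|^2$.

Let $m$ be the midpoint of $f$ and $v$. By \eqref{mid}, $I(v)\ge2I(m)+\frac12\E(\rho_v)$. Apply Lemma \ref{calib} to $m$ and to $v$, average the two resulting bounds for $I(v)$, and use the trace inequality on $K$. We obtain
\[
I(v)\ge\tfrac14N^2-C\big(1+N+\|\rho_v\|_{L^2(K)}\big).
\]
By the Poincar\'e inequality on $K$, it now suffices to show that $\|\rho_v\|_{L^2(Z)}\le C(1+N)$. This is immediate if $X$ is not parabolic.

If $X$ is parabolic, then $\Gamma$ is non-abelian, since $X\ne\C,\C^*$. Take a compact connected Lipschitz domain in the preimage of $K$ that contains a lift $\tilde Z$ of $Z$ and both translates $\gamma_i\tilde Z$. The Poincar\'e inequality there gives a point $a\in T_F$ with $\|d(v,a)\|_{L^2}\le CN$. By equivariance,
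\[
d(a,\gamma_ia)\le d(a,v(\gamma_iz))+d(v(z),a).
\]
Integrating over $z\in\tilde Z$ gives $d(a,\gamma_ia)\le CN$. By Lemma \ref{proper}, $d(a,o)\le C(1+N)$, and the required bound follows.
\end{proof}

\subsection{Taking a limit}
The tree $T_F$ need not be locally compact, so we choose a minimizing sequence that is Cauchy.

\begin{prop}\label{limit}
There is an equivariant, locally minimizing map $u:\X\to T_F$ with $d(u,f)\in W_0$. Its Hopf differential $q$ lies in $Q(P)$. If $K$ is empty, then
\begin{equation}\label{three-bound}
\int_X\Delta(q,P)^2\le3\D_P(F).
\end{equation}
\end{prop}

\begin{proof}
Let $I_0=\inf_{\mathcal C}I$, so $-\infty<I_0\le0$. The sets $\mathcal C_n=\{I\le I_0+1/n\}$ are nested and closed under taking midpoints. The numbers $\mu_n=\inf_{\mathcal C_n}\int_Z\rho_v^2$ increase, and they are bounded by Lemma \ref{bounded}. Choose $v_n\in\mathcal C_n$ with $\int_Z\rho_{v_n}^2\le\mu_n+1/n$.

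For $k\ge n$, compare $v_n$ and $v_k$ with their midpoint, which lies in $\mathcal C_n$. Inequality \eqref{mid} and the CAT(0) inequality give, respectively,
\[
\E\big(d(v_n,v_k)\big)\le\frac4n,\qquad\frac14\int_Zd(v_n,v_k)^2\le\mu_k-\mu_n+\frac1n .
\]
By the Poincar\'e inequality, $v_n$ converges in $L^2_{\rm loc}$ to an equivariant map $u$. The energies are locally bounded, since $|dv_n|\le|df|+|d\rho_{v_n}|$. By lower semicontinuity \cite[Theorem 1.6.1]{KS}, $u$ is locally Sobolev. Also $\E(d(v_n,u))\le4/n$, so \eqref{drho} gives
\begin{equation}\label{strong}
\int_X\Delta(\Phi_{v_n},\Phi_u)^2\to0 .
\end{equation}
The functions $\rho_{v_n}$ are bounded in the Hilbert space $W_0$ and converge locally to $d(u,f)$. Hence $d(u,f)\in W_0$.

To see that $u$ minimizes, let $w$ be an equivariant map that differs from $u$ only over a compact subset of a disk $D\subset X$. Choose $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ on that subset. Let $w_n\in\mathcal C$ be the point a fraction $\chi$ of the way from $v_n$ to $w$. Convexity of the metric gives
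\[
|dw_n|\le(1-\chi)|dv_n|+\chi|dw|+d(v_n,u)|d\chi| .
\]
By \eqref{strong}, the right side tends to $|dw|$ in $L^2(D)$. Since $I(w_n)\ge I(v_n)-1/n$, we conclude that $\int_D|dw|^2\ge\int_D|du|^2$.

By Lemma \ref{harm}, $q=\Phi_u$ is holomorphic. By \eqref{drho}, $\Delta(q,\Phi_F)$ is square-integrable, so $q\in Q(P)$. Finally, \eqref{three-bound} follows from Lemma \ref{calib} for $v_n$, from \eqref{strong}, and from $I_0\le0$.
\end{proof}

\subsection{Finishing the proof}
Write $u=p\circ c_q$ as in Lemma \ref{harm}, and let $\rho=d(u,f)$.

\begin{lem}\label{nofold}
The map $p:T_q\to T_F$ is an isometric embedding.
\end{lem}

\begin{proof}
We may assume $q\not\equiv0$. In this proof, leaves and rays are those of $q$. Apply Lemmas \ref{pot}(a) and \ref{rays} to $q$ and $-q$, with $K$ empty. They show that almost every horizontal or vertical ray satisfies
\begin{equation}\label{star}
\rho\to0\ \text{ if its length is finite},\qquad\rho=o(s)\ \text{ if its length is infinite}.
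\end{equation}
All rays below are chosen with this property.

Any two points of $\X$ that are not zeros are joined by finitely many horizontal and vertical arcs. So the segment between their images in $T_q$ is a finite union of pieces on which $p$ is isometric. If $p$ is not isometric on the whole segment, then it folds. That is, there are subsegments $J_1,J_2$, meeting only at a common endpoint $o$, that are mapped isometrically onto the same segment $J$.

For almost every $t\in J$, the points of $J_1$ and $J_2$ over $t$ are not branch points, and their fibres are regular leaves $\ell_1,\ell_2$. Fix such a $t$. Call a vertical ray from $\ell_i$ \emph{inward} if it enters the half of $\X\setminus\ell_i$ containing the other leaf, and \emph{outward} otherwise. The $u$-image of an inward ray is a geodesic that leaves $t$ along $J$ towards $p(o)$. The image of an outward ray is a geodesic that leaves $t$ along $J$ in the opposite direction.

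Choose outward rays $\beta_i$ from points $z_i\in\ell_i$. Choose $t'$ in the interior of the common initial segment of $u(\beta_1)$ and $u(\beta_2)$. Let $S^+$ be the side of $t'$ containing $t$, and $S^-$ the side containing the tails of both $u(\beta_i)$. Join $z_1$ to $z_2$ by a simple smooth arc $\tau$ in the region between $\ell_1$ and $\ell_2$. Then $L^-=\beta_1\cup\tau\cup\beta_2$ is a properly embedded line that meets $\ell_1$ only at $z_1$. By \eqref{star}, $f$ maps both of its tails into $S^-$.

Now build a line $L^+$ from the two halves of $\ell_1$ at $z_1$. Keep a half if its length is finite. If its length is infinite, follow it for a distance greater than $\int_\tau|\Re\sqrt q|$, and then continue along an inward vertical ray. Horizontal arcs minimize $\int|\Re\sqrt q|$, so this ray misses $L^-$, the rest of $\ell_1$, and the other such ray. Thus $L^+$ is a properly embedded line that crosses $L^-$ at $z_1$ and meets it nowhere else. By \eqref{star}, $f$ maps both of its tails into $S^+$. This contradicts Lemma \ref{link}.
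\end{proof}

\subsection*{Conclusion of the proof of Theorem \ref{main}}
By Lemma \ref{nofold}, $T_q$ embeds in $T_F$, and $c_q$ becomes $u$. Since $\rho\in W_0$, Proposition \ref{equiv} shows that $F_q$ is equivalent to $F$. Uniqueness is Proposition \ref{unique}, and Proposition \ref{bigon} completes the proof of the bijection.

If $P$ is holomorphic and $U=X$, then $\D_P(F_P)=0$. The first inequality of \eqref{stab} is \eqref{three-bound}, together with uniqueness. The second is Proposition \ref{bigon} with $F=F_P$. \qed

\section{Relation to poles, and examples}

\begin{proof}[Proof of Corollary \ref{cor:germ}]
Choose $K$ so that $F$ is the horizontal foliation of $P$ near $\overline U$. Vertical arcs in $U$ are transverse to $F$, so every point is good and $\D_P(F)=0$. Let $q$ and $\rho$ be as in \S4, so that $T_q\subset T_F$ and $\rho\in W_0$.

The functions $\rho$ and $r=d(f,T_q)\le\rho$ are subharmonic near $\overline U$. Apply Lemma \ref{pot}(b) to $(\rho-\max_K\rho)^+$ and to $(r-\max_Kr)^+$. It shows that both $\rho$ and $r$ attain their maxima on $K$. In particular $\rho$ is bounded.

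Every point of $\X$ is interior to an arc that $f$ maps onto a geodesic segment, with the point going to its interior. Along a geodesic, the distance to a subtree has no positive interior maximum. So $r=0$ and $T_q=T_F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qc}]
Let $w=x+iy$ be a natural coordinate of $\psi$ composed with $g$. Take $K$ empty, $P=4(\partial x)^2$ and $F=g^*F_\psi$. Then $P$ is a principal part and every point is good. Moreover
\[
\sqrt P=(w_z+\overline{w_{\bar z}})\,dz,\qquad\sqrt{\Phi_F}=(w_z-\overline{w_{\bar z}})\,dz .
\]
So $\D_P(F)\le4\eta$. The stated bound follows from \eqref{three-bound}, since $(\sqrt{12}+1)^2<20$.

It remains to show that $T_q=T_F$. The map $f$ sends almost every vertical leaf $\beta$ of $P$ onto a geodesic. Consider either direction along $\beta$. If it has finite length, then $\rho\to0$. If it is divergent of infinite length, then \eqref{escape} holds and $\rho=o(s)$. If it is recurrent, then $f\circ\beta$ has infinite length and $\liminf\rho<\infty$. In each case $u\circ\beta$ gets beyond any given point of $f(\beta)$ in that direction. So $u(\beta)\supset f(\beta)$, and $T_q$ is dense in $T_F$.
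\end{proof}

\subsection*{Finitely many poles}
In the setting of \cite[Theorem 1]{GW2}, $X$ is a punctured compact surface with $\chi(X)<0$. Let $P$ be the square of the prescribed principal part of $\sqrt q$ near each puncture. By Lemma \ref{lem:pole}, $Q(P)$ is exactly the set of differentials considered there.

The condition on residues in that theorem allows one to choose a representative of the given foliation that coincides with the foliation of $P$ near the poles \cite[\S4]{GW2}. Corollary \ref{cor:germ} then gives existence. Measure-equivalence amounts to an equivariant isometry of leaf spaces that respects the labelling of the half-planes. It therefore implies (E1), while (E2) is empty. So Proposition \ref{unique} gives uniqueness.

\subsection*{Other singularities}
Let $X$ be the complement of an infinite discrete set in an open surface, and let $P$ have poles of order at least two at these points. By Lemma \ref{lem:pole}, the differential of Theorem \ref{main} has the prescribed principal part at every one of them.

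At an essential singularity, $Q(P)$ can be infinite-dimensional. For example, take $P=\sin z\,dz^2$ on $\C$. Let $h$ be entire, of exponential type less than $\frac12$, and square-integrable on $\R$. Then $q=(\sin z+h)\,dz^2$ lies in $Q(P)$, because $\Delta(q,P)^2\le|h|^2/|\sin z|$. By Theorem \ref{plane}, these differentials have pairwise inequivalent foliations.

\subsection*{The hypotheses are needed}
\begin{enumerate}
\item \emph{The term $\int_{B_F}|P|$.} Identify a neighborhood of a puncture with $\{x>1\}/i\mathbb Z$, and let $P=dz^2$ there, with $z=x+iy$. Let $F$ have closed leaves around the puncture, with collapsing map $\operatorname{dist}(y,\mathbb Z)+\log x$. Then $\Delta(\Phi_F,P)\le1/x$ is square-integrable. But the loop around the puncture has height $0$ for $F$, and height $1$ for every $q\in Q(P)$.

\item \emph{Condition} (E1). Let $\zeta=e^{2\pi i/5}$. The differentials $(z^3+1)dz^2$ and $(z^3+\zeta^2)dz^2$ on $\C$ have the same principal part, and a rotation carries one foliation to the other.

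\item \emph{Condition} (E2). On the unit disk with $P=0$, the differentials $dz^2$ and $-dz^2$ have isometric leaf spaces, and (E1) is empty.

\item \emph{The exclusion of $\C$ and $\C^*$.} On $\C$, take $P=-dz^2/z^2$ near $\infty$. On $\C^*$, take the same $P$ near $\infty$ and take $-4\,dz^2/z^2$ near $0$. In both cases a foliation by concentric circles is compatible (on $\C$, take $f=\log^+|z|$). But $Q(P)$ is empty by Lemma \ref{lem:pole}.
\end{enumerate}

\appendix

\section{The plane and the punctured plane}

\begin{thm}\label{plane}
Theorem \ref{main} holds for $X=\C$ and $X=\C^*$ if $U=X$, $P$ is holomorphic, and $P$ is not of the form $c\,dz^2$ or $c\,dz^2/z^2$, respectively.
\end{thm}

\begin{proof}
The hypothesis on $X$ was used only in Lemma \ref{bounded}. Since $K$ is empty, Lemma \ref{calib} and \eqref{mid} show that $I$ is bounded below and that $\E(\rho_v)$ is bounded when $I(v)\le1$. Suppose, for a contradiction, that $I(v_n)\le1$ and that the mean of $\rho_{v_n}$ over $Z$ tends to infinity.

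\emph{Step 1. There are sets $E_1,E_2,E_3\subset\X$ of positive area with the following property. For $z_i\in E_i$, the vertical leaves through the $z_i$ are divergent in $X$ in both directions, and none of them separates the other two in $\X$.}

The vertical leaf space of $P$ in $\X=\C$ has a branch point. Otherwise its collapsing map would be the real part of an entire function $w$, with $P=dw^2$, and almost every level set of $\Re w$ would be a single leaf. Then $w$ would be injective, hence affine, and this case was excluded.

By the Poincar\'e--Bendixson argument, a regular leaf in $X$ is closed or divergent in both directions (see \cite[\S15]{Streb}). If there are no closed leaves, take leaves in three different sides of a branch point. If there are closed leaves, then $X=\C^*$, and a generator $\gamma$ of $\Gamma$ fixes a point of the leaf space. The closed leaves are nested, so they lie in an interval of the leaf space. Hence there is a band of leaves that are not closed. For a typical leaf $\beta$ in this band, $\beta,\gamma\beta,\gamma^2\beta$ give three distinct points equidistant from the fixed point. None lies between the other two, and we take leaves close to these.

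\emph{Step 2. For almost every such triple, the $f$-images of the three leaves have no common end.}

Since $X$ is parabolic, almost every divergent ray has infinite length, by Lemma \ref{rays}(b). By \eqref{escape}, the image of each leaf has two ends. They are distinct because the leaf contains good points, so they span a line in $T_F$. Suppose the three lines share a ray, and take an interior point of it, with sides $S^\pm$. Each leaf has one tail mapped into $S^+$ and the other into $S^-$. The two tails of each leaf are adjacent in the cyclic order of all six. So the sign changes at least three times around the circle, and hence at least four times. This contradicts Lemma \ref{link}.

\emph{Step 3.} Choose the subsurfaces $\Omega_n$ in the proof of Lemma \ref{calib} for $v_n$ so that they exhaust $X$. For $z\in E_i$, let $a_n(z)$ be the maximal vertical arc through $z$ lying over $\Omega_n$. Let $\sigma_n(z)$ be the segment joining the $f$-images of its endpoints. As $v_n=f$ at these endpoints, \eqref{cross} gives
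\[
\int_{a_n(z)}e\,ds\ge2\,d\big(v_n(z),\sigma_n(z)\big).
\]
By \eqref{excess}, $\int_{\Omega_n}e\,dA$ is bounded. All the maximal arcs, and the set $V$, contribute non-negatively to this integral. Shrink each $E_i$ so that it lies in a small disk, and so that its leaves spend a bounded time in the projection of that disk. Then $\int_{E_i}d(v_n,\sigma_n)\,dA$ is bounded in $n$.

The energies of $v_n$ and $\rho_{v_n}$ are bounded on compact sets. So the Poincar\'e inequality and Fatou's lemma give a triple $z_i\in E_i$ as in Step 2, and a subsequence, along which
\[
d\big(v_n(z_i),\sigma_n(z_i)\big)\ \text{ and }\ d\big(v_n(z_1),v_n(z_i)\big)\ \text{ are bounded},\qquad\rho_{v_n}(z_1)\to\infty .
\]
Thus $v_n(z_1)$ goes to infinity while staying a bounded distance from all three segments $\sigma_n(z_i)$. The endpoints of these segments converge to the ends of the three lines. So a subsequence of $v_n(z_1)$ converges to an end common to all three, contradicting Step 2.
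\end{proof}

\end{document}
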